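\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fp}{\mathfrak{p}}
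\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KV}{K_0(Var/k)}
\newcommand{\zm}{\zeta_{\mathrm{mot}}}

\title{On the Irrationality of motivic zeta functions of cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the motivic zeta function of a smooth cubic surface of Picard rank one, over any field of characteristic zero, is not rational, even after inverting the class $\LL$ of the affine line. The same holds for del Pezzo surfaces of degree at most three with maximal Galois action. Thus the Larsen--Lunts rationality criterion for surfaces fails over non-closed fields, and Porzio's rationality theorem modulo $\LL$ does not lift to the Grothendieck ring. The proof combines a functional equation for the classes of Hilbert schemes of points with a motivic invariant built from the singularities of quantum cohomology.
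\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Outline}\label{s1}

Let $k$ be a field of characteristic zero and let $X$ be a smooth projective surface over $k$. Kapranov \cite{Ka} collected the symmetric powers of $X$ in the \emph{motivic zeta function}
\[
\zm(X,t)=\sum_{n\geq 0}[\Sym^n_X]\,t^n\in \KV[[t]].
\]
It is called \emph{rational} if it is a quotient of two polynomials, the denominator having invertible constant term. This paper is about its rationality when $X$ is geometrically rational.

The zeta function of a smooth projective curve is rational, with or without a rational point \cite{Ka,Li}. For complex surfaces there is a complete answer as well.

\begin{theorem*}[\cite{LL2}, Larsen--Lunts]
If $k=\C$, then $\zm(X,t)$ is rational if and only if $X$ has negative Kodaira dimension.
\end{theorem*}

The ``if'' part uses a ruling of $X$, and a geometrically rational surface over a non-closed field need not have one. Porzio showed that the conclusion survives modulo $\LL=[\mathbb{A}^1_k]$.

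\begin{theorem*}[\cite{Po}, Porzio]
If $X$ is geometrically rational, then the stable birational type of $\Hilb^n_X$ is eventually periodic in $n$, and $\zm(X,t)$ is rational over $\KV/(\LL)$.
\end{theorem*}

This leaves the question whether $\zm(X,t)$ itself is rational. The known irrationality theorems do not reach it. Those of \cite{LL1,LL2,LL3,Sh} need non-zero differential forms or non-negative Kodaira dimension. Ershov's rationally connected examples \cite{Er} have dimension at least four and are already irrational modulo $\LL$.

\subsection{Results}

The answer is negative for every minimal cubic surface.

\begin{thm}\label{main}
Let $X$ be a smooth cubic surface over $k$ with $\Pic(X)$ of rank one. There are a field $F$ and a ring homomorphism $\KV\to F$, sending $\LL$ to $1$, under which $\zm(X,t)$ is not a rational function. In particular $\zm(X,t)$ is rational neither over $\KV$ nor over $\KV[\LL^{-1}]$.
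\end{thm}

For example, the surface $x^3+y^3+z^3+2w^3=0$ over $\Q$ has a zeta function which is rational at $\LL=0$ and irrational at $\LL=1$.

Galkin and Shinder \cite{GS} express $[\Hilb^2_X]$ through $[X]$ and the scheme of lines on $X$. The source of Theorem \ref{main} is that the next Hilbert scheme brings a new class.

\begin{thm}\label{indep}
Let $X$ be as above. The classes $[X]$ and $[\Hilb^3_X]$ are algebraically independent over $\Z$ in $\KV/(\LL-1)$.
\end{thm}

\subsection{Application to del Pezzo surfaces}

\begin{thm}\label{dp}
Let $X$ be a del Pezzo surface of degree $d\leq 3$ over $k$ such that the Galois group acts on $\Pic(X_{\overline k})$ through the whole Weyl group $W(E_{9-d})$. Then the conclusion of Theorem \ref{main} holds for $X$.
\end{thm}

\subsection{Outline}
Section \ref{s2} collects the results we quote. The deepest is Iritani's blow-up formula for quantum cohomology.

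In Section \ref{s3} we blow up three collinear points of $X$ and prove a quadratic functional equation for the Hilbert schemes of the resulting elliptic surface. The tools are the wall-crossing and blow-up formulas for rank two sheaves \cite{EG,Yo1}, \cite[\S 6]{Go} and Fourier--Mukai transforms \cite{Br,BH,Yo2}. We give the arguments because we need them over $k$ and cannot divide by $\LL-1$. In Section \ref{s4} we show that a rational zeta function compatible with this equation depends on at most one parameter.

It remains to find two independent parameters. In Section \ref{s5} we construct an invariant $\mu$ on $\KV$. The idea of extracting additive invariants from quantum cohomology at a general invariant parameter is that of the \emph{atoms} of Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY}. What we record is the tangent cone of the spectrum of quantum cohomology at its Galois-fixed points, and we prove that this is compatible with products. In Section \ref{s6} we use the characters of $W(E_6)$ to prove Theorem \ref{indep}; no Gromov--Witten invariant of $\Hilb^3_X$ has to be computed. Section \ref{s7} concludes.

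\subsection{Notation}
We write $\mathfrak{a}\subset\KV$ for the ideal generated by $\LL-1$ and by the classes of varieties which admit a morphism to $\Spec k'$ for some finite field extension $k'\neq k$. The even and odd parts of a series $P(x)$ are $P_{\mathrm{ev}}$ and $P_{\mathrm{odd}}$.

\section{Preliminaries}\label{s2}

\subsection{The Grothendieck ring}
By Bittner \cite{Bi}, the group $\KV$ is generated by smooth projective varieties, subject to $[\varnothing]=0$ and to $[\mathrm{Bl}_ZV]-[D]=[V]-[Z]$, where $Z$ is smooth and $D$ is the exceptional divisor. For a smooth projective surface $S$, G\"ottsche's formula reads
\begin{equation}\label{gottsche}
\sum_{n\ge0}[\Hilb^n_S]\,x^n=\prod_{m\geq1}\zm(S,\LL^{m-1}x^m)
\end{equation}
(see \cite{Go}, and \cite{LL3,Po} for non-closed fields).

We use three standard rules without comment. A morphism which is bijective on geometric points preserves the class. If all the scheme-theoretic fibers of $V\to B$ have the class of the base change of a fixed $c\in\KV$, then $[V]=c[B]$. A variety with an action of a split torus is congruent to its fixed locus modulo $\LL-1$.

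\subsection{Cubic surfaces}
Let $X$ be a smooth cubic surface, $W=W(E_6)$, and $\Pi$ the reflection representation of $W$. The cohomology of $X_{\overline k}$ is $\mathsf H=\mathbf 1^{3}\oplus\Pi$, and $W$ is the monodromy group of the family of all smooth cubic surfaces. The Galois group acts through a subgroup $G\subseteq W$. The Picard rank is one if and only if $\Pi^G=0$.

\begin{fact}[\cite{Fr}]\label{reps}
We have $\Sym^2\Pi=\mathbf 1\oplus\Pi_{20}$ and $\Lambda^2\Pi=\Pi_{15}$, with $\Pi_n$ irreducible of dimension $n$. The only constituent of $\Pi^{\otimes3}$ of dimension less than $20$ is $\Pi$. There are $w_9,w_6\in W$ whose characteristic polynomials on $\Pi$ are $u^6+u^3+1$ and $(u+1)^2(u^4+u^2+1)$.
\end{fact}

\begin{fact}[\cite{Na,LQW}]\label{hilb}
The cohomology ring of $\Hilb^n$ of a complex rational surface is generated by the K\"unneth components of the Chern character of the universal subscheme. In particular it is spanned by algebraic classes. For a cubic surface, $H^*(\Hilb^3)\cong\Sym^3\mathsf H\oplus\mathsf H^{\otimes2}\oplus\mathsf H$ as a representation of $W$.
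\end{fact}

The last space has dimension $255$. The traces of $w,w^2,w^3$ on $\mathsf H$ are $3,3,0$ for $w_9$ and $1,3,1$ for $w_6$. Hence
\begin{equation}\label{traces}
\tr(w_9\,|\,H^*(\Hilb^3))=9+9+3=21,\qquad \tr(w_6\,|\,H^*(\Hilb^3))=2+1+1=4.
\end{equation}

\subsection{Quantum cohomology}
For $V$ smooth and projective over $k$, let $A(V)$ be the space of algebraic cycles on $V_{\overline k}$ with complex coefficients, modulo homological equivalence. The Galois group acts on it through a finite quotient. Virtual classes are algebraic and compatible with base change. So the big quantum product $\star_t$, for $t\in A(V)$, is a Galois-equivariant product on $A(V)$, with coefficients power series in $t$ and in Novikov variables $Q^d$. If $t=\sum t_a\phi_a$, the operators $z\,\partial/\partial t_a+\phi_a\star_t$ commute. Since $V$ descends to a subfield of $\C$, results on complex varieties apply.

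Let $i:Z\hookrightarrow V$ be smooth of pure codimension $r\geq2$, put $\rho=c_1(N_{Z/V})$, and let $\varphi:\widetilde V\to V$ be the blow-up, with exceptional divisor $D$. Send the Novikov variables of $\widetilde V$ and of $Z$ to
\[
Q^{\varphi_*d}q^{-D\cdot d}\qquad\text{and}\qquad Q^{i_*d}q^{-\rho\cdot d/(r-1)}
\]
in $\C[q^{\pm1/(r-1)}][[Q]]$. Set $\deg Q^d=c_1(V)\cdot d$ and $\deg q=r-1$. The coordinate of a class of codimension $j$ has degree $1-j$.

\begin{theorem}[Iritani]\label{iritani}
Over this ring there is a homogeneous, invertible, Galois-equivariant formal change of variables $\tilde t\mapsto(\tau,\varsigma_0,\dots,\varsigma_{r-2})$ whose differential is a ring isomorphism
\[
(A(\widetilde V),\star_{\tilde t})\cong(A(V),\star_\tau)\times\prod_{j=0}^{r-2}(A(Z),\star_{\varsigma_j}).
\]
At $Q=\tilde t=0$ the divisor part of $\tau$ is zero, and that of $\varsigma_j$ is a complex multiple of $\rho$.
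\end{theorem}

For the whole cohomology this is \cite[Thm.\ 1.1, Cor.\ 1.2, Thm.\ 5.18]{Ir1}. The restriction to algebraic classes is the last remark of \cite{Ir2}. Two points deserve an explanation.

\emph{Galois equivariance.} By \cite[\S5.8]{Ir1} and \cite[\S3]{Ir2}, the change of variables and the accompanying isomorphism $\Psi$ of quantum $D$-modules are determined by their values $\tau^\circ,\varsigma_j^\circ,\Psi^\circ$ at $Q=\tilde t=0$, through the Birkhoff factorization
\begin{equation}\label{birkhoff}
(\Psi^\circ)^{-1}\mathsf S=\mathsf S'\,\Psi^{-1},\qquad \mathsf S'1=1+\tilde t/z+O(z^{-2}).
\end{equation}
Here $\mathsf S$ is the direct sum of the normalized fundamental solutions of $V$ and of the copies of $Z$. The initial values are universal expressions in the Chern classes of $N_{Z/V}$ and in the pull-backs and push-forwards of the blow-up square. On algebraic classes they, and $\mathsf S$, commute with the Galois action. By uniqueness so does the solution of \eqref{birkhoff}.

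\emph{Geometrically disconnected centers} (compare \cite[Thm.\ 5.2]{Fa}). We argue over $\C$ by induction on the number of components. Write $Z=Z_1\sqcup Z_2$ and blow up $Z_1$ and then $Z_2$, with variables $q_1,q_2$. At $Q=0$ only curves in the fibers of the exceptional divisors contribute. Moreover $\tau_i^\circ$ is supported on $Z_i$, and $\Psi_i^\circ$ commutes with restriction to, and push-forward from, subvarieties disjoint from $Z_i$. So uniqueness in \eqref{birkhoff} shows that at $Q=\tilde t=0$ the second decomposition takes its initial values for all $q_1$, and that the first one, evaluated at $\tau_2^\circ$, changes only by the addition of $\tau_2^\circ$ to $\tau_1^\circ$. The two can therefore be composed, as series in $q_1/q_2$. The composite satisfies \eqref{birkhoff} with initial values $\tau^\circ_1+\tau^\circ_2$ and $\Psi_1^\circ\Psi_2^\circ$. Solving \eqref{birkhoff} order by order shows that its coefficients are Laurent polynomials in roots of $q_1,q_2$. We may thus set $q_1=q_2=q$, and the initial values become the same universal expressions for $Z$.

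\section{A Functional Equation for Hilbert schemes}\label{s3}

In this section $X$ is a smooth cubic surface with three distinct collinear $k$-points, whose line meets none of the $27$ lines. Let $p:Y\to X$ be their blow-up, with exceptional curves $\sigma_1,\sigma_2,\sigma_3$. The planes through the line define an elliptic fibration $Y\to\PP^1$ with geometrically integral fibers, and the $\sigma_i$ are sections. If $H=-p^*K_X$, the class of a fiber is $f=H-\sum\sigma_i=-K_Y$. Put
\[
P(x)=\sum_{n\ge0}[\Hilb^n_Y]x^n,\qquad \vartheta_j=\sum_{m\in j+2\Z}x^{m^2/2},\qquad \alpha=\vartheta_0^2-\vartheta_1^2\in1+x\Z[[x]].
\]

\begin{proposition}\label{funceq}
There is $\gamma\in\Z((x))$ such that $(\alpha P)_{\mathrm{ev}}(x)\equiv\gamma(x)P(x^2)^2$ modulo $\mathfrak a$.
\end{proposition}

We obtain it by computing moduli spaces of rank two sheaves for the polarizations $f$ and $H$.

\subsection{The polarization $f$}
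Fix a section $\sigma$ and coprime integers $r>0$ and $d$. Consider torsion-free sheaves $E$ on $Y$ of rank $r$, with $c_1(E)\in d\sigma+\Z f$, which are stable on the generic fiber. Such a sheaf is simple and $\Ext^2(E,E)=\Hom(E,E(-f))^\vee=0$. Hence
\begin{equation}\label{dim}
2n(E):=1-\chi(E,E)\geq0.
\end{equation}
These are the stable sheaves for $H+sf$ with $s\gg0$, and they have fine moduli spaces \cite[\S7]{Br}. Let $M_n(r,d)$ be the moduli space of those with $n(E)=n$, up to twist by $\cO(f)$. Thus $M_n(1,d)=\Hilb^n_Y$.

\begin{lemma}\label{fm}
We have $[M_n(2,1)]=[\Hilb^n_Y]$ in $\KV$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{The class $[M_n(r,d)]$ depends only on $\pm d$ modulo $r$.} Twisting by $\cO(\sigma)$ adds $r$ to $d$. Stratifying by the double dual gives
\[
[M_n(r,d)]=\sum_{l\geq0}[M^{\mathrm{lf}}_{n-rl}(r,d)]\,[\mathrm{Quot}(\cO_Y^r,l)],
\]
where lf denotes the locally free locus. Here we use that vector bundles are Zariski locally trivial, so that the class of the scheme of length $l$ quotients depends only on the rank. Dualizing identifies $M^{\mathrm{lf}}_m(r,d)$ with $M^{\mathrm{lf}}_m(r,-d)$.

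\textbf{Step 2.} \emph{If $d>0$ and $r+d>n$, then $M_n(r,d)\cong M_n(d,r)$.} Let $\Phi$ be the relative Fourier--Mukai transform given by the Poincar\'e sheaf, and let $\DD E$ be the derived dual of $\Phi E$. We use the following standard properties \cite{Br,BK}, \cite[Ch.\ 6]{BBH}. The functor $\DD$ is an anti-equivalence whose square is the identity, up to a twist by a multiple of $f$. On the generic fiber it takes a stable bundle of rank $r$ and determinant $d\sigma$ to one of rank $d$ and determinant $r\sigma$. If $T$ is a stable sheaf on a closed fiber with $\chi(T)<0$, then so is $\DD T$. If $T$ is a point, or stable with $\chi(T)\geq0$, then $\DD T$ is a sheaf on that fiber placed in degree one.

Let $E\in M_n(r,d)$. For these $T$ we have $\Hom(T,\DD E[i])=\Hom(E,\DD T[i])$. For a point $T$ this vanishes unless $i=1,2$, by Serre duality and because $E$ is torsion-free. So $\DD E$ is locally a complex of vector bundles in degrees $-1,0$. It is a sheaf, since it is one on the generic fiber, and its torsion is supported on fibers.

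If the torsion were non-zero it would contain some $T$. Then $E$ would map non-trivially to a stable sheaf on a fiber with negative Euler characteristic. The image $B$ has $\chi(B)<0$, so
\[
\chi(B,E)=\chi(E,B)=r\chi(B)-c_1(E)\cdot c_1(B)\leq-r-d,\qquad\chi(B,B)=0.
\]
The kernel $E'$ of $E\to B$ then has $n(E')\leq n-r-d<0$, against \eqref{dim}. So $\DD E\in M_n(d,r)$. The construction works in families and is its own inverse.

\textbf{Step 3.} Let $r_0=1,r_1,r_2,\dots$ be the denominators of the Farey sequence of order $\max(n,2)$. Consecutive ones are coprime, $r_i+r_{i+1}>n$, and $r_{i+1}$ divides $r_i+r_{i+2}$. Therefore
\[
[M_n(r_i,r_{i+1})]=[M_n(r_{i+1},r_i)]=[M_n(r_{i+1},r_{i+2})].
\]
We conclude when we reach the fraction $1/2$.
\end{proof}

Let $c$ be one of the classes $H$ and $H'=H-\sigma_1-\sigma_2$. Both $c\cdot H$ and $c\cdot f$ are odd. For a nef class $J$, let $M_J(c,\Delta)$ be the moduli space of rank two torsion-free sheaves, slope-stable for $J$, with $c_1=c$ and $4c_2-c_1^2=\Delta$. Put
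\[
F^J_c(x)=\sum_\Delta[M_J(c,\Delta)]\,x^{(\Delta-3)/2}.
\]
The exponent is $n(E)$. It is odd for $c=H$ and even for $c=H'$, since $H^2=3$ and $H'^2=1$. The classes $H-2\sigma_3$ and $H'$ have degree one on the fibers, so each is a section modulo $f$. Lemma \ref{fm} gives
\begin{equation}\label{atf}
F^f_H=P_{\mathrm{odd}},\qquad F^f_{H'}=P_{\mathrm{ev}}.
\end{equation}

\subsection{From $f$ to $H$}

\begin{lemma}\label{wall}
There is $\gamma_c\in\Z((x))$ with $F^f_c-F^H_c\equiv\gamma_c(x)P(x^2)^2$ modulo $\mathfrak a$.
\end{lemma}

\begin{proof}
Fix $\Delta$ and put $J_s=H+sf$, which is ample for $s>0$. Over $\overline k$, a saturated rank one subsheaf gives an extension
\begin{equation}\label{ext}
0\to \cI_{Z_1}(D_1)\to E\to \cI_{Z_2}(D_2)\to0.
\end{equation}
With $\xi=D_1-D_2$ and $l=|Z_1|+|Z_2|$ we have $\Delta=4l-\xi^2$. Let $\Xi$ be the set of $\xi\in c+2\Pic(Y_{\overline k})$ with $\xi\cdot H<0<\xi\cdot f$ and $-\xi^2\leq\Delta$. It is finite by the Hodge index theorem. Stability changes only at the walls, the values $s_0$ with $\xi\cdot J_{s_0}=0$ for some $\xi\in\Xi$. It agrees with $H$-stability for small $s$ and with $f$-stability for large $s$.

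A sheaf which becomes unstable as $s$ increases through $s_0$ is, in a unique way, an extension \eqref{ext} with $\xi\in\Xi$ and $\xi\cdot J_{s_0}=0$. Conversely, such an extension is $J_{s_0}$-semistable. A subsheaf destabilizing it just below $s_0$ must embed in $\cI_{Z_2}(D_2)$ with finite colength. So it is stable there unless it splits outside a finite set. By Hartogs' theorem, the classes which split outside a finite set form the kernel of
\[
\Ext^1(\cI_{Z_2}(D_2),\cI_{Z_1}(D_1))\to\Ext^1(\cI_{Z_2}(D_2),\cO(D_1)),
\]
which is $\Hom(\cI_{Z_2},\cO_{Z_1})$. The groups $\Hom$ and $\Ext^2$ between the two ends of \eqref{ext} vanish, because neither $\xi$ nor $-\xi-f$ is effective. So the first $\Ext^1$ has dimension
\[
e(\xi)=l-1-\tfrac12(\xi^2+\xi\cdot f).
\]
The sheaves which become stable at $s_0$ have the same description, with $-\xi$ in place of $\xi$.

The strata indexed by a non-trivial Galois orbit of classes $\xi$ lie in $\mathfrak a$. If $\xi$ is invariant, then $D_1$ and $D_2$ are defined over $k$, since $Y(k)\ne\varnothing$. The stratum is then piecewise a complement of projective bundles over $\bigsqcup_{a+b=l}\Hilb^a_Y\times\Hilb^b_Y$. Modulo $\LL-1$ its fibers have class $e(\xi)-\dim\Hom(\cI_{Z_2},\cO_{Z_1})$. The second term is the same for $\xi$ and $-\xi$, and $e(-\xi)-e(\xi)=\xi\cdot f$. So the lemma holds with $\gamma_c=\sum(\xi\cdot f)\,x^{(-\xi^2-3)/2}$, summed over the invariant $\xi\equiv c$ modulo $2$ with $\xi\cdot H<0<\xi\cdot f$.
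\end{proof}

\subsection{The polarization $H$}

\begin{lemma}\label{blow}
We have $\vartheta_0^2F^H_{H'}\equiv\vartheta_1^2F^H_H$ modulo $\LL-1$.
\end{lemma}

\begin{proof}
A sheaf $E$ is $H$-stable if and only if the vector bundle $E_0=(p_*E)^{\vee\vee}$ is stable on $X$. For both values of $c$ we have $c_1(E_0)=-K_X$, and these bundles have fine moduli spaces. For fixed $\Delta$ and $N\gg0$, every $E$ is a subsheaf of $p^*E_0(N\sum\sigma_i)$. Trivialize $E_0$ near the three points. Then $E$ amounts to a finite length quotient of $E_0$ away from these points together with, for each $i$, a subsheaf of $\cO(N\sigma_i)^2$ whose quotient is supported on $\sigma_i$.

The space of these last subsheaves depends only on the formal neighborhood of $\sigma_i$, which is that of the exceptional curve in $\mathrm{Bl}_0\mathbb A^2$. So $\mathbb G_m^2\times\mathbb G_m^2$ acts on it. The fixed points are the sums $\cI_1(a\sigma_i)\oplus\cI_2(b\sigma_i)$, where $\cI_1,\cI_2$ are monomial ideals of total colength $l$ at the two torus-fixed points of $\sigma_i$. Such a sum contributes $(a+b)\sigma_i$ to $c_1$ and $4l+(a-b)^2$ to $\Delta$. Hence for $a+b=j$ the local generating series is $\vartheta_j\prod_m(1-x^{2m})^{-4}$ modulo $\LL-1$. It follows that $F^H_H\equiv S\,\vartheta_0^3$ and $F^H_{H'}\equiv S\,\vartheta_0\vartheta_1^2$ with the same series $S$.
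\end{proof}

\begin{proof}[Proof of Proposition \ref{funceq}]
The series $\vartheta_0^2$ is even and $\vartheta_1^2$ is odd. By \eqref{atf} and Lemmas \ref{wall} and \ref{blow},
\[
(\alpha P)_{\mathrm{ev}}=\vartheta_0^2F^f_{H'}-\vartheta_1^2F^f_H\equiv(\vartheta_0^2\gamma_{H'}-\vartheta_1^2\gamma_H)\,P(x^2)^2.\qedhere
\]
\end{proof}

\section{Rational solutions of the Functional Equation}\label{s4}

\begin{proposition}\label{oneparam}
Let $F$ be a field of characteristic zero, let $g\in F(t)$ with $g(0)=1$, and put $P(x)=\prod_{m\geq1}g(x^m)$. Suppose that
\begin{equation}\label{fe}
(\alpha P)_{\mathrm{ev}}(x)=\gamma(x)P(x^2)^2
\end{equation}
for some $\alpha,\gamma\in1+x\Z[[x]]$. Then the Taylor coefficients of $g$ generate a field of transcendence degree at most one over $\Q$.
\end{proposition}

\begin{proof}
Write $g=\prod_i(1-b_it)^{e_i}$ with distinct $b_i\in\overline F^\times$ and non-zero integers $e_i$. If the claim fails, two of the $b_i$ are algebraically independent. So we can embed $\Q(b_i)_i$ in a complete algebraically closed non-archimedean field, trivially valued on $\Q$, in which two of the numbers $\rho_i=\log|b_i|$ are positive with irrational ratio. Rescale so that $\max\rho_i=1$. Then some positive $\rho_i$ is irrational. From now on sums run over the $i$ with $\rho_i>0$. We group these into \emph{classes}, according to $\rho_i\Q$.

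\textbf{Step 1: $P$ has no poles.} The product $P$ is meromorphic on $|x|<1$, where $|\alpha|=|\gamma|=1$. Its order at $x_0$ is the sum of the $e_i$ with $b_ix_0^m=1$ for some $m$, so the orders are bounded. By \eqref{fe}, a pole at $x_0$ forces a pole of at least twice the order at one of $\pm\sqrt{x_0}$. Hence there is no pole. This has two consequences.
\begin{enumerate}
\item[(a)] If $\rho_i$ is maximal in its class, then $e_i>0$, since $e_i$ is the order of $P$ at $1/b_i$.
\item[(b)] The sum of $e_i\rho_i$ over a class is non-negative. Indeed, if $\rho_i/s\in\Z$ for all $i$ in the class, then this sum divided by $s$ is the number of zeros of $P$ on $|x|=e^{-s}$.
\end{enumerate}

\textbf{Step 2: an equality of norms.} The logarithm of the Gauss norm of $P$ on $|x|=e^{-s}$ is
\[
\phi(s)=\sum_ie_i\sum_{n\geq1}\max(\rho_i-ns,0).
\]
Let $N>0$ be an even common denominator of the rational $\rho_i$, and let $m\equiv1\pmod N$ be positive. Then $m\rho_i\in\Z$ only if $\rho_i=1$. So on the circle $|x|=e^{-1/m}$,
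\[
\alpha(x)P(x)=(\text{a monomial})\cdot h(x^m)\cdot(1+\epsilon(x)),\qquad h(y)=\prod_{\rho_i=1}(1-b_iy)^{e_i},
\]
where $\epsilon$ is a Laurent series of norm less than one. By (a), $h$ is a non-constant polynomial. Its constant and leading terms have norm one.

For $m=1$ the monomial is $1$, and $\gamma(x)P(x^2)^2-1$ has norm less than one. By \eqref{fe} the degree of $h$ is odd. For every $m$ as above it follows that the even and odd parts of $h(x^m)$ both have norm one. So $(\alpha P)_{\mathrm{ev}}$ has the same norm as $P$, and \eqref{fe} gives $\phi(1/m)=2\phi(2/m)$.

Let $\|y\|$ be the distance from $y$ to $2\Z$. For $y\geq0$ we have $\sum_{n\geq1}(-1)^n\max(y-n,0)=\frac12(\|y\|-y)$. The equality of norms therefore reads $\sum e_i(\|m\rho_i\|-m\rho_i)=0$. Letting $m$ grow and using (b), we find
\begin{equation}\label{zero}
\sum_{i\in\mathcal D}e_i\rho_i=0\ \text{ for each class }\mathcal D,\qquad\sum_ie_i\|m\rho_i\|=0\ \text{ for }m=1,\,1+N,\,1+2N,\dots
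\end{equation}

\textbf{Step 3: the contradiction.} Choose a $\Q$-linear map $\ell:\R\to\Q$ with $\ell(1)=0$ and some $\ell(\rho_i)\neq0$. Put $y_i(\theta)=\rho_i+\theta\ell(\rho_i)$. By Kronecker's theorem, each point $(y_i(\theta))_i$ is a limit modulo $2$ of the points $(m\rho_i)_i$. So $\sum e_i\|y_i(\theta)\|=0$ for all real $\theta$. The ratio $y_i(\theta)/\rho_i$ is constant on each class, so \eqref{zero} also gives $\sum e_i|y_i(\theta)|=0$. Hence
\[
\sum_ie_i\bigl(|y_i(\theta)|-\|y_i(\theta)\|\bigr)=0.
\]
The bracket is zero if $|y_i(\theta)|\leq1$ and positive otherwise. Let $\theta_0\geq0$ be the largest number with all $|y_i(\theta_0)|\leq1$. For $\theta$ slightly larger, some $|y_i(\theta)|$ exceed one, and this happens only when $\rho_i$ is maximal in its class. By (a) the sum is positive, a contradiction.
\end{proof}

\section{A Motivic invariant from Quantum Cohomology}\label{s5}

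Let $\Gamma$ be the product of the multiplicative group $\{h\in\Q(u):h(0)=1\}$ and the additive group $\Z$. It is torsion-free, so its group ring $\Z[\Gamma]$ is a domain. Let $\mathcal C\subset\KV$ be the subring generated by the smooth projective varieties whose geometric cohomology is spanned by algebraic classes. We will attach an element $\mu(V)\in\Z[\Gamma]$ to each smooth projective $V$ and prove the following.

\begin{proposition}\label{measure}
The assignment $V\mapsto\mu(V)$ extends to an additive map $\mu:\KV\to\Z[\Gamma]$ such that $\mu(1)=1$, $\mu(\mathfrak a)=0$, and $\mu(yc)=\mu(y)\mu(c)$ for all $y\in\KV$ and $c\in\mathcal C$.
\end{proposition}

\subsection{Fixed factors and their types}
Let $G$ be a finite group and $\Omega$ a field of characteristic zero. A \emph{family} consists of a power series ring $\cO=\Omega[[t]]$, with $G$ acting linearly on the variables, and a finite free commutative $\cO$-algebra $\cQ$ with a compatible action. Write $t=(t',t'')$, where the $t'$ are invariant and the $t''$ span a representation $N$ without invariants. Choose an algebraically closed field $K\supset\Omega[[t']]$. The \emph{slice}
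\[
\cQ\otimes_\cO K[[t'']]
\]
is a product of complete local rings of dimension $\dim N$. Those which are stable under $G$ are the \emph{fixed factors}.

\begin{definition}\label{type}
Let $R$ be a fixed factor and let $C=\gr R$ be its graded ring for the maximal ideal. Let $T\subseteq C_1$ be the smallest subspace such that the ideal of relations of $C$ is generated by polynomials in $T$. Its annihilator is the space of translations preserving the cone $\Spec C$. Let $\overline C\subseteq C$ be the subalgebra generated by $T$, so that $C\cong\overline C\otimes\Sym(C_1/T)$. The \emph{type} of $R$ is
\[
\Bigl((1-u)^{\dim N}\sum_{n\ge0}\dim_K(C_n)\,u^n,\ \ \dim\Spec\overline C+\dim_KC_1^G\Bigr)\in\Gamma.
\]
We let $\mu(\cQ)\in\Z[\Gamma]$ be the sum of the types of the fixed factors.
\end{definition}

The first entry of a type is a polynomial. Types do not change when $K$ is enlarged.

There is also a description without coordinates. Let $\fp=(t'')$ be the ideal of the fixed locus of $\Spec\cO$. Consider the primes $\fq$ of $\cQ$ over $\fp$ which lie in the fixed locus of $\Spec\cQ$. They are the generic points of its components of dimension $\dim\cO/\fp$. Each gives $[\kappa(\fq):\kappa(\fp)]$ fixed factors, with graded ring $\gr(\cQ_\fq)\otimes_{\kappa(\fq)}K$. So $\mu(\cQ)$ is invariant under equivariant isomorphisms, including those which are not linear in $t$.

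The slice of a completed tensor product over $\Omega$ is the completed tensor product of the slices. Graded rings, and their subalgebras $\overline C$, are tensored as well. Hence
\begin{equation}\label{formal}
\mu(\cQ_1\times\cQ_2)=\mu(\cQ_1)+\mu(\cQ_2),\qquad\mu(\cQ_1\widehat\otimes_\Omega\cQ_2)=\mu(\cQ_1)\mu(\cQ_2).
\end{equation}
In particular, adding variables on which the multiplication does not depend leaves $\mu$ unchanged.

\subsection{The invariant of a variety}
From now on $\Omega$ is a complete algebraically closed non-archimedean field, containing $\C$ with the trivial absolute value, and containing a group of elements $\varpi^c$ ($c\in\R$) with $|\varpi^c|=e^{-c}$. The group $G$ is a finite quotient of the Galois group, large enough to act on all the spaces $A(V)$ under consideration.

Let $\Lambda$ be the lattice of curve classes on $V_{\overline k}$ modulo those orthogonal to all invariant divisors. A \emph{base point} consists of a homomorphism $\psi:\Lambda\to\Omega^\times$ such that $\omega=-\log|\psi|$ is ample, and an invariant class $a\in A(V)\otimes\Omega$ whose coordinates have absolute value less than one. Substitute $\psi(d)$ for $Q^d$ in $\star_{a+t}$. This makes $A(V)\otimes\Omega[[t]]$ a family $\cQ(V)$.

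\begin{lemma}
The element $\mu(V):=\mu(\cQ(V))$ does not depend on the base point.
\end{lemma}

\begin{proof}
Expand the quantum product in $t''$. By the unit and divisor equations, the coefficients come from a ring $\mathcal A$ independent of the base point. It consists of the complex power series in the $Q^d$, for effective $d\in\Lambda$, and in the invariant coordinates $t^\flat$ of codimension at least two. The map $\mathcal A\to\Omega[[t']]$ is
\[
Q^d\mapsto\psi(d)\,e^{(a+t')\cdot d},\qquad t^\flat\mapsto a^\flat+t^\flat.
\]
It suffices to show that this map is injective, for then all the slices come from one algebra by extension of the field $K$.

The kernel is stable under $\partial/\partial t^\flat$ and under $Q^d\mapsto(D\cdot d)Q^d$ for invariant divisors $D$. Given a non-zero element of it, choose $d_0$ of least $\omega$-degree among the exponents which occur. Using these operators we can remove the other exponents of that degree, and make the coefficient of $Q^{d_0}$ have a non-zero constant term. The image then has absolute value $|\psi(d_0)|\neq0$ at $t'=0$, a contradiction.
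\end{proof}

\subsection{Superfluous parameters}
The next lemma gives both the product formula and our access to $\Hilb^3_X$. It rests on the Poisson property of the spectral cover found in \cite{HMT}, and is close in spirit to the unfolding theorem of \cite{HM}.

\begin{lemma}\label{unfold}
Let $A(V)=A_0\oplus A_1$ be a $G$-stable decomposition, with coordinates $t=(s,\lambda)$. Put $\cQ=\cQ(V)$ and let $\cQ_0=\cQ/(\lambda)$, a family over $\Omega[[s]]$. If $A_0$ generates the $\Omega$-algebra $\cQ/(t)$, then $\mu(V)=\mu(\cQ_0)$.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the kernel of the surjection $\cO[p]\to\cQ$ given by $p_a\mapsto\phi_a$. Give $\cO[p]$ the Poisson bracket with $\{p_a,t_b\}=\delta_{ab}$. For $F\in\cO[p]$, let $\widehat F$ be the operator on $\cQ[z]$ obtained by replacing $p_a$ with $z\,\partial/\partial t_a+\phi_a\star$. Then $F\in\mathcal J$ if and only if $\widehat F\equiv0$ modulo $z$. Also $[\widehat F,\widehat{F'}]\equiv z\widehat{\{F,F'\}}$ modulo $z^2$. Hence $\{\mathcal J,\mathcal J\}\subseteq\mathcal J$.

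By Nakayama's lemma $A_0$ generates $\cQ$ over $\cO$. So $\mathcal J$ contains elements $F_j=p_{\lambda_j}-\Phi_j(t,p_s)$. By averaging we may assume that $p_{\lambda_j}\mapsto F_j$ is $G$-equivariant. The operators $\{F_j,-\}$ induce derivations $\partial_j$ of $\cQ$ with $\partial_j\lambda_i=\delta_{ij}$. The map
\[
\cQ\to\cQ_0[[\lambda]],\qquad y\mapsto\sum_{n\ge0}\frac1{n!}\sum_{j_1,\dots,j_n}(\partial_{j_1}\cdots\partial_{j_n}y\bmod\lambda)\,\lambda_{j_1}\cdots\lambda_{j_n}
\]
is an equivariant ring homomorphism. It fixes $\lambda$ and is the identity modulo $\lambda$. Both rings are $\lambda$-adically complete and $\lambda$ is a regular sequence in both, so it is an isomorphism.

Split $\lambda=(\lambda',\lambda'')$ as before. The primes $\fq$ contributing to $\mu(\cQ)$ now correspond to the primes $\fq_0$ contributing to $\mu(\cQ_0)$, by $\fq=(\fq_0,\lambda'')$. We have $\gr(\cQ_\fq)=\gr((\cQ_0)_{\fq_0})\otimes\kappa(\fq)[\lambda'']$, so the types agree.

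It remains to compare the degrees, since the isomorphism need not fix $s$. The sequence $\lambda'$ is regular on $\cQ/\fq\cong(\cQ_0/\fq_0)[[\lambda']]$. So this finite $\cO/\fp$-module becomes free after localization at the prime $(\lambda')$. Its rank is therefore the rank of $\cQ_0/\fq_0$ over $\Omega[[s']]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{measure}]
By \eqref{formal}, $\mu$ is additive on disjoint unions, and $\mu(\Spec k)=1$.

\textbf{Blow-ups.} In Theorem \ref{iritani} put $Q^d=\varpi^{\omega\cdot d}$ and $q=\varpi^{-\epsilon}$, with $\omega$ invariant and ample on $V$ and $\epsilon>0$ small. By homogeneity all the coefficients converge. A monomial with exponent $d$ in the codimension $j$ part of $\tau(0)$ or $\varsigma_i(0)$ has valuation
\[
\omega\cdot d+\epsilon\,(c_1(V)\cdot d+j-1)/(r-1).
\]
For $j\geq1$ this is positive, unless $d=0$ and $j=1$. That term occurs only in $\varsigma_i$ and is a multiple of $\rho$; we absorb it in $\psi$ by the divisor equation. The parts of codimension zero do not affect the product. As $\omega|_Z+\epsilon\rho/(r-1)$ is ample, we have obtained base points for $V$ and for each copy of $Z$.

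On $\widetilde V$ we are at $a=0$, with $-\log|\psi|=\varphi^*\omega+\epsilon D$. By homogeneity, multiplying $\psi(d)$ by $\varpi^{2\epsilon c_1(\widetilde V)\cdot d}$ gives an isomorphic family. The new class $\varphi^*(\omega+2\epsilon c_1(V))-(2r-3)\epsilon D$ is ample, so this family computes $\mu(\widetilde V)$. Theorem \ref{iritani} and \eqref{formal} now give
\begin{equation}\label{bl}
\mu(\widetilde V)=\mu(V)+(r-1)\mu(Z).
\end{equation}
Blowing up $V\times\PP^1$ along $Z\times0$, and then along the strict transform of $Z\times\PP^1$, gives the blow-up of $\widetilde V\times\PP^1$ along $D\times0$. Applying \eqref{bl} to both descriptions yields $\mu(D)=r\mu(Z)$. So Bittner's relations hold, and $\mu$ extends to $\KV$.

\textbf{Products.} If the cohomology of $V'$ is algebraic, then $A(V\times V')=A(V)\otimes A(V')$. Take a product of base points and let $A_0=A(V)\otimes1+1\otimes A(V')$. By the quantum K\"unneth formula \cite{Be,Kau}, the family over $A_0$ is $\cQ(V)\widehat\otimes\cQ(V')$, up to a repeated unit coordinate. It is generated by $A_0$. Lemma \ref{unfold} and \eqref{formal} give $\mu(V\times V')=\mu(V)\mu(V')$.

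\textbf{The ideal $\mathfrak a$.} The family of $\PP^1$ is $\cO\times\cO$. So $\mu(\LL)=1$, and $\mu$ kills the multiples of $\LL-1$. The class of a variety over $k'\neq k$ is a combination of classes of smooth projective $k'$-varieties. These have no Galois-stable geometric component, hence no fixed factor.
\end{proof}

\section{The invariants of $X$ and of $\Hilb^3_X$}\label{s6}

Let $X$ be a smooth cubic surface of Picard rank one, so that $G\subseteq W$ and $\Pi^G=0$. We take base points with $a=0$ and $\psi(d)=\varpi^{\omega\cdot d}$, where $\omega$ is $W$-invariant. Gromov--Witten invariants are deformation invariant, so the whole group $W$ acts on the families of $X$ and of $\Hilb^3_X$. Put
\[
\mathbf a=(1+6u+u^2,\,0)\in\Gamma.
\]

\begin{proposition}\label{twoparam}
The elements $\mu(X)$ and $\mu(\Hilb^3_X)$ of $\Z[\Gamma]$ are algebraically independent over $\Q$.
\end{proposition}

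We compute $\mu(X)$, and then show that $\mu(\Hilb^3_X)$ involves a different type.

\begin{lemma}\label{muX}
We have $\mu(X)=1+\mathbf a$.
\end{lemma}

\begin{proof}
Here $N\cong\Pi$. Consider first the closed fiber $\mathsf H\otimes K$ of the slice. As $\Sym^2\Pi$ does not contain $\Pi$, there is an invariant element $v$ with $m\star m'=(m\cdot m')v$ for $m,m'\in\Pi$. It deforms the point class, so $v\neq0$. Associativity gives $v\star m=0$ and $v^2=0$. Invariant elements act on $\Pi\oplus Kv$ by scalars, so this is a nilpotent ideal of codimension two.

The fiber is not local, because small quantum multiplication by $c_1$ at $Q=1$ has the two eigenvalues $21$ and $-6$ (see \cite{CM}, \cite[App.\ B]{She}). So the fiber is $K\times B$, where $B=K\oplus\Pi\oplus Kv$. The same use of associativity shows that $B=\Sym\Pi/(\Pi_{20})$. The factor of the slice above $K$ is regular and has trivial type.

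Let $R$ be the other factor and $C=\gr R$. Since $R/NR=B$, the ring $R$ is Gorenstein of dimension six. It is not regular, as $B$ is not a complete intersection. Hence $C_1\cong\Pi\otimes K^2$. A reduction of $R$ by six general linear forms is Gorenstein of embedding dimension six, so $R$ has multiplicity at least $8$.

The relations $\Pi_{20}$ of $B$ lift to $R$, and by equivariance the lifts have no linear term. So $C$ has a space of quadratic relations $\Pi_{20}\otimes\ell\ell'\subset\Sym^2\Pi\otimes\Sym^2K^2$, with $\ell,\ell'\in K^2$ non-zero.

Suppose that $\ell,\ell'$ are independent. The relations say that the symmetric product of two vectors $y,y'\in\Pi^\vee$ is a multiple of the invariant quadric, which has rank six. They define the union of $\{y=0\}$ and $\{y'=0\}$, with a generically reduced structure. So $C$ would have multiplicity at most two, which is false.

Thus $\ell,\ell'$ are proportional and $C$ is a quotient of $B\otimes\Sym\Pi$. This ring is free of rank $8$ over $\Sym\Pi$, and $C$ has dimension six and multiplicity at least $8$. So $C=B\otimes\Sym\Pi$, and $R$ has type $\mathbf a$.
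\end{proof}

\begin{lemma}\label{muH}
Some type occurring in $\mu(\Hilb^3_X)$ is not of the form $\mathbf a^r$ with $r\geq0$.
\end{lemma}

\begin{proof}
Let $A_0\subset A(\Hilb^3_X)$ be the sum of the isotypic components of $\mathbf 1$ and $\Pi$. By Fact \ref{hilb} it generates the cohomology ring. It also generates $\cQ/(t)$, whose multiplication reduces to the cup product modulo the maximal ideal of the valuation ring of $\Omega$. By Lemma \ref{unfold} we may use the family over $A_0$. Since $A_0^G=A_0^W$, the group $W$ acts on the slice, and $N$ is a multiple of $\Pi$.

Suppose that a closed point of the slice is fixed by a subgroup of $W$ without invariants in $\Pi$. Then all the generators of type $\Pi$ vanish at it, so it is fixed by $W$. Let $w$ be $w_9$ or $w_6$; neither has the eigenvalue $1$ on $\Pi$. It follows that $G$, $W$ and $w$ have the same fixed factors. The closed fiber of the slice is the cohomology, so
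\begin{equation}\label{sumtr}
\tr(w\,|\,H^*(\Hilb^3))=\sum_{R\text{ fixed}}\tr(w\,|\,R/NR).
\end{equation}

Let $R$ be a fixed factor of type $\mathbf a^r$, and keep the notation of Definition \ref{type}. The space $C_1$ involves only $\mathbf 1$ and $\Pi$, and $C_1^G=0$. So it is a multiple of $\Pi$. The algebra $\overline C$ is Artinian, with Hilbert series $(1+6u+u^2)^r$. Hence $T\cong\Pi^r$ and $C_1/T\cong N$. The multiplicity $8^r$ of $R$ is at most $\dim_KR/NR\leq255$, so $r\leq2$.

\textbf{Step 1.} \emph{As a representation, $\overline C\cong(\mathbf 1\oplus\Pi\oplus\mathbf 1)^{\otimes r}$.} We use Fact \ref{reps}. The case $r=0$ is trivial. For $r=1$, the line $\overline C_2$ is a quotient of $\Sym^2\Pi$, hence trivial. For $r=2$ the dimensions are $1,12,38,12,1$. The only $38$-dimensional quotient of $\Sym^2(\Pi^2)=\mathbf 1^3\oplus\Pi_{20}^3\oplus\Pi_{15}$ is $\mathbf 1^3\oplus\Pi_{20}\oplus\Pi_{15}$. The constituents of $\overline C_3$ occur in $\Pi^{\otimes3}$, so $\overline C_3\cong\Pi^2$. Then $\overline C_4$ occurs in $\Pi^{\otimes2}$ and is trivial.

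\textbf{Step 2.} \emph{We have $\tr(w\,|\,R/NR)=\tr(w\,|\,\overline C)$.} Write $R$ as an equivariant quotient of $S=K[[C_1]]$. For a finite equivariant $S$-module $M$ put $\eta(M)=\sum(-1)^i\tr(w\,|\,\mathrm{Tor}^S_i(M,K))$. This is additive, and is unchanged on passing to the associated graded module. So
\[
\eta(R)=\tr(w\,|\,\overline C)\det(1-w\,|\,T),\qquad\eta(R/NR)=\tr(w\,|\,R/NR)\det(1-w\,|\,C_1).
\]
The Koszul complex of $N$ gives $\eta(R/NR)=\eta(R)\det(1-w\,|\,N)$. As $C_1\cong T\oplus N$ and the determinants are non-zero, the claim follows.

Thus $R$ contributes $2^r$ to \eqref{sumtr} for $w_9$. For $w_6$ it contributes $1$ if $r=0$, and $0$ otherwise. These two numbers have the same parity. By \eqref{traces} the totals are $21$ and $4$, so some fixed factor has another type.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twoparam}]
Let $\mathbf b$ be the type given by Lemma \ref{muH}. Its first entry is a polynomial and $1+6u+u^2$ is irreducible over $\Q$. So no positive power of $\mathbf b$ is a power of $\mathbf a$. Choose a homomorphism $\Gamma\to\Q$ which vanishes on $\mathbf a$ and is positive on $\mathbf b$, and grade the domain $\Z[\Gamma]$ by it. Then $\mu(X)=1+\mathbf a$ is transcendental and of degree zero, while the top component of $\mu(\Hilb^3_X)$ has positive degree. Hence there is no polynomial relation between them.
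\end{proof}

\begin{corollary}[Theorem \ref{indep}]
The classes $[X]$ and $[\Hilb^3_X]$ are algebraically independent over $\Z$ in $\KV/(\LL-1)$.
\end{corollary}

\begin{proof}
Both lie in $\mathcal C$, where $\mu$ is a ring homomorphism, and $\mu$ kills the ideal $(\LL-1)$.
\end{proof}

\section{Irrationality of the Motivic Zeta function}\label{s7}

\begin{corollary}[Theorem \ref{main}]
Let $X$ be a smooth cubic surface of Picard rank one over $k$. Then $\zm(X,t)$ is irrational under some ring homomorphism from $\KV$ to a field which sends $\LL$ to $1$.
\end{corollary}

\begin{proof}
Base change is a ring homomorphism which preserves zeta functions, so we may replace $k$ by $k(X\times X)$. This does not change the Picard rank. The line through the two generic points meets $X$ in three distinct rational points and avoids the $27$ lines. Let $Y$ be the surface of Section \ref{s3}.

By Fact \ref{hilb} and \eqref{gottsche}, the Hilbert schemes and symmetric powers of $X$ and $Y$ have their classes in $\mathcal C$. Let $F_0$ be the fraction field of $\Z[\Gamma]$, and suppose that $\mu(\zm(X,t))$ lies in $F_0(t)$. Then so does
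\[
g(t)=\mu(\zm(Y,t))=\mu(\zm(X,t))/(1-t)^3.
\]
By \eqref{gottsche} we have $\mu(P(x))=\prod_mg(x^m)$. By Propositions \ref{funceq} and \ref{measure} this series satisfies \eqref{fe}, and comparing lowest terms shows that $\gamma\in1+x\Z[[x]]$. By Proposition \ref{oneparam}, the coefficients of $g$ generate a field of transcendence degree at most one. By \eqref{gottsche} this field contains $\mu(X)$ and $\mu(\Hilb^3_X)$, which contradicts Proposition \ref{twoparam}.

Finally, the ring $\KV\otimes_{\mathcal C}F_0$ is non-zero, since $\mu$ maps it $F_0$-linearly onto $F_0$. Let $F$ be one of its residue fields. The homomorphism $\KV\to F$ agrees on $\mathcal C$ with $\mu$ followed by $F_0\subseteq F$. An irrational series over $F_0$ remains irrational over $F$.
\end{proof}

\begin{corollary}[Theorem \ref{dp}]
The same holds for a del Pezzo surface $X$ of degree $d\leq3$ on which the Galois group acts through $W(E_{9-d})$.
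\end{corollary}

\begin{proof}
The subgroup fixing each of $3-d$ disjoint exceptional curves is $W(E_6)$. Over its fixed field, $X$ is the blow-up of a cubic surface $X'$ of Picard rank one at $3-d$ rational points. There $\zm(X,t)=\zm(X',t)/(1-\LL t)^{3-d}$, and Theorem \ref{main} applies to $X'$.
\end{proof}

\begin{remark}
Since $\mu(\LL)=1$, the proof says nothing about rings in which $\LL-1$ is inverted, such as the Grothendieck ring of stacks. We also do not decide whether \emph{every} del Pezzo surface of degree one or two and Picard rank one has an irrational zeta function.
\end{remark}

\begin{thebibliography}{KKPY}
\bibitem[BBH]{BBH} C. Bartocci, U. Bruzzo, D. Hern\'andez Ruip\'erez, \emph{Fourier--Mukai and Nahm transforms in geometry and mathematical physics}, Birkh\"auser, 2009.
\bibitem[Be]{Be} K. Behrend, \emph{The product formula for Gromov--Witten invariants}, J. Algebraic Geom. 8 (1999).
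\bibitem[BH]{BH} M. Bernardara, G. Hein, \emph{The Euclid--Fourier--Mukai algorithm for elliptic surfaces}, arXiv:1002.4986.
\bibitem[Bi]{Bi} F. Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. 140 (2004).
\bibitem[Br]{Br} T. Bridgeland, \emph{Fourier--Mukai transforms for elliptic surfaces}, J. Reine Angew. Math. 498 (1998).
\bibitem[BK]{BK} I. Burban, B. Kreu\ss ler, \emph{On a relative Fourier--Mukai transform on genus one fibrations}, Manuscripta Math. 120 (2006).
\bibitem[CM]{CM} B. Crauder, R. Miranda, \emph{Quantum cohomology of rational surfaces}, in The moduli space of curves, Birkh\"auser, 1995.
\bibitem[EG]{EG} G. Ellingsrud, L. G\"ottsche, \emph{Variation of moduli spaces and Donaldson invariants under change of polarization}, J. Reine Angew. Math. 467 (1995).
\bibitem[Er]{Er} A. V. Ershov, \emph{Higher Brauer invariants and birational geometry}, arXiv:2612.44275.
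\bibitem[Fa]{Fa} A. Fay, \emph{Equivariant irrationality of very general symmetric Verra fourfolds}, arXiv:2605.30439.
\bibitem[Fr]{Fr} J. S. Frame, \emph{The classes and representations of the groups of 27 lines and 28 bitangents}, Ann. Mat. Pura Appl. 32 (1951).
\bibitem[GS]{GS} S. Galkin, E. Shinder, \emph{The Fano variety of lines and rationality problem for a cubic hypersurface}, arXiv:1405.5154.
\bibitem[Go]{Go} L. G\"ottsche, \emph{On the motive of the Hilbert scheme of points on a surface}, Math. Res. Lett. 8 (2001).
\bibitem[HM]{HM} C. Hertling, Yu. Manin, \emph{Unfoldings of meromorphic connections and a construction of Frobenius manifolds}, in Frobenius manifolds, Vieweg, 2004.
\bibitem[HMT]{HMT} C. Hertling, Yu. Manin, C. Teleman, \emph{An update on semisimple quantum cohomology and F-manifolds}, arXiv:0803.2769.
\bibitem[Ir1]{Ir1} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.
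\bibitem[Ir2]{Ir2} H. Iritani, \emph{Notes on the decomposition theorem for blowups}, arXiv:2604.10028.
\bibitem[Ka]{Ka} M. Kapranov, \emph{The elliptic curve in the S-duality theory and Eisenstein series for Kac--Moody groups}, arXiv:math/0001005.
\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
\bibitem[Kau]{Kau} R. Kaufmann, \emph{The tensor product in the theory of Frobenius manifolds}, arXiv:math/9806082.
\bibitem[LL1]{LL1} M. Larsen, V. Lunts, \emph{Motivic measures and stable birational geometry}, Mosc. Math. J. 3 (2003).
\bibitem[LL2]{LL2} M. Larsen, V. Lunts, \emph{Rationality criteria for motivic zeta functions}, Compos. Math. 140 (2004).
\bibitem[LL3]{LL3} M. Larsen, V. Lunts, \emph{Irrationality of motivic zeta functions}, Duke Math. J. 169 (2020).
\bibitem[LQW]{LQW} W.-P. Li, Z. Qin, W. Wang, \emph{Vertex algebras and the cohomology ring structure of Hilbert schemes of points on surfaces}, Math. Ann. 324 (2002).
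\bibitem[Li]{Li} D. Litt, \emph{Zeta functions of curves with no rational points}, Michigan Math. J. 64 (2015).
\bibitem[Na]{Na} H. Nakajima, \emph{Heisenberg algebra and Hilbert schemes of points on projective surfaces}, Ann. of Math. 145 (1997).
\bibitem[Po]{Po} M. Porzio, \emph{On the stable birationality of Hilbert schemes of points on surfaces}, arXiv preprint, August 2024.
\bibitem[Sh]{Sh} V. Shein, \emph{Singularities of symmetric powers and irrationality of motivic zeta functions}, arXiv:2508.15065.
\bibitem[She]{She} N. Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. IH\'ES 124 (2016).
\bibitem[Yo1]{Yo1} K. Yoshioka, \emph{The Betti numbers of the moduli space of stable sheaves of rank 2 on $\PP^2$}, J. Reine Angew. Math. 453 (1994).
\bibitem[Yo2]{Yo2} K. Yoshioka, \emph{Stability and Fourier--Mukai transforms on an elliptic surface}, arXiv:2604.26204.
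\end{thebibliography}

\end{document}
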